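\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}

\title{\textbf{On the Bryant conjecture for constant mean curvature\\ hypersurfaces in space forms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every local hypersurface with constant mean curvature and constant scalar curvature in a four-dimensional space form is isoparametric. For minimal hypersurfaces of $S^4$ this is the Bryant conjecture, recently settled by Qian and Tao. For minimal hypersurfaces of $\mathbb H^4$ it confirms a conjecture of Cheng and Peng, without their completeness assumption. The main tool holds in every dimension: a local hypersurface of a space form with constant mean and scalar curvatures always extends to a complete one.
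\end{abstract}

\section{Introduction}

Let $M^n$ be a hypersurface in the simply connected space form $\M^{n+1}(c)$, with shape operator $A$, mean curvature $H=\frac1n\tr A$ and trace-free part $\phi=A-H\,\mathrm{Id}$. Its scalar curvature is $n(n-1)(c+H^2)-|\phi|^2$. So when $H$ is constant, the scalar curvature is constant exactly when $|\phi|^2$ is. Isoparametric hypersurfaces satisfy both conditions, and one asks whether there are others. For closed hypersurfaces of $S^4$ there are none, by the work of Peng and Terng \cite{PT1,PT2}, de Almeida and Brito \cite{AB}, and Chang \cite{Ch1,Ch2}. Complete minimal hypersurfaces of $S^4$ were studied by Cheng \cite{Cheng}, and the complete case in $\R^4$ was settled by Cheng and Wan \cite{CW}. The local question goes back to Bryant (see \cite{Ch1}).

\medskip
\textbf{Bryant Conjecture.} Every local minimal hypersurface of $S^4$ with constant scalar curvature is isoparametric.
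\medskip

Chang \cite{Ch1} proved this when a multiple principal curvature occurs, and Qian and Tao \cite{QT} have now proved the remaining case. Their argument uses both $H=0$ and $c>0$. For arbitrary $H$ and $c$, local rigidity is known in dimensions $n\ge4$ when there are at most three distinct principal curvatures (see \cite{CCL} and its references), but those results do not cover $n=3$. In $\mathbb H^4$ even the complete minimal case has been open. Cheng and Peng \cite{CP} conjectured that a complete minimal hypersurface of $\mathbb H^4(-1)$ with constant scalar curvature is totally geodesic, and they proved $|A|^2\le\frac{21}{29}$.

In this paper we solve the three-dimensional local problem for all $H$ and $c$.

\begin{theorem}\label{thm:main}
Let $M^3$ be a local hypersurface of $\M^4(c)$, $c\in\R$, with constant mean curvature and constant scalar curvature. Then $M^3$ is isoparametric. Thus it is locally totally umbilic, a standard product with two principal curvatures, or, when $c>0$, a Cartan tube around the Veronese surface.
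\end{theorem}

\begin{remark}
``Local hypersurface'' stands for a smooth immersion of a connected manifold, which need not be complete. We always fix a unit normal field, passing to a double cover if necessary.
\end{remark}

The proof rests on an extension theorem, valid in all dimensions.

\begin{theorem}\label{thm:ext}
Let $x:M^n\to\M^{n+1}(c)$, $n\ge2$, be a local hypersurface with constant mean and scalar curvatures. Then there are a complete hypersurface $\hat x:\hat M\to\M^{n+1}(c)$ with the same mean and scalar curvatures and a local isometry $\iota:M\to\hat M$ such that $x=\hat x\circ\iota$.
\end{theorem}

We record two consequences. The first contains the conjecture of Cheng and Peng. The second is a local Peng--Terng type gap theorem. It uses the recent preprint \cite{LXXZ}, on which nothing else here depends.

\begin{corollary}\label{cor:hyp}
A local minimal hypersurface of $\mathbb H^4$ or $\R^4$ with constant scalar curvature is totally geodesic.
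\end{corollary}

\begin{corollary}\label{cor:gap}
If a local minimal hypersurface of the unit sphere $S^{n+1}$, $n\ge4$, has constant $|A|^2>n$, then $|A|^2>\frac85n$.
\end{corollary}

Several ingredients come from earlier work. The use of the extrema of $\tr\phi^3$ is due to Peng and Terng, and the study of a multiple principal curvature through second derivatives of $A$ is due to Chang. We follow \cite{QT} for the pair of Bochner-type identities, for the pointwise bounds on $\nabla^kA$, and in using the symbols of the equations to determine higher jets. The compactness theorem of \cite{QT} rests on a computation special to minimal hypersurfaces of $S^4$. We replace it by an argument combining the Ritt--Kolchin method of separants \cite{Ko} with resolution of singularities.

Section~\ref{sec2} contains the identities in dimension three and three local lemmas. Section~\ref{sec3}, which uses only the conventions of \S2.1, proves Theorem~\ref{thm:ext}. Section~\ref{sec4} proves Theorem~\ref{thm:main} and the corollaries.

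\section{Basic notations and three crucial lemmas}\label{sec2}

\subsection{Tensor convention}
We identify $A$ with the second fundamental form $h$ and work in orthonormal frames. Put $T_{ijk}=h_{ij;k}$ and $U_{ijkl}=h_{ij;kl}$. The Codazzi equation says that $T$ is symmetric. The Ricci identity and the Gauss equation read
\begin{equation}\label{ricci}
\begin{gathered}
B_{I;kl}-B_{I;lk}=\sum_{s,b}R_{kli_sb}B_{I(s\mapsto b)},\\
R_{klib}=c(\delta_{li}\delta_{kb}-\delta_{ki}\delta_{lb})+h_{li}h_{kb}-h_{ki}h_{lb},
\end{gathered}
\end{equation}
where $I(s\mapsto b)$ is $I=(i_1,i_2,\dots)$ with $i_s$ replaced by $b$. Subscripts on a function denote covariant derivatives. A \emph{solution} is a local hypersurface with constant $H$ and constant $|\phi|^2$. Solutions are real analytic, by the regularity theory for analytic elliptic equations \cite{Mo}.

\subsection{Geometric preliminaries and reduction}
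Let $M^3$ be a solution. If $\phi=0$ it is totally umbilic. Otherwise we rescale the ambient metric so that $|\phi|^2=6$. \emph{This normalization is used throughout Sections \ref{sec2} and \ref{sec4}.} Let $\mu_1\ge\mu_2\ge\mu_3$ be the eigenvalues of $\phi$, and set
\[
\lambda_i=H+\mu_i,\quad K_{ij}=c+\lambda_i\lambda_j,\quad F=\tfrac16\tr\phi^3,\quad \kappa=6-3(c+H^2).
\]
Then
\begin{equation}\label{CH}
\mu_i^3=3\mu_i+2F,\qquad \tr\phi^4=18,\qquad \tr\phi^5=30F .
\end{equation}
We have $|F|\le1$, and the $\mu_i$ are distinct exactly when $|F|<1$. The hypersurface is isoparametric exactly when $F$ is constant. Reversing the normal changes $(H,F,\kappa)$ into $(-H,-F,\kappa)$.

In a principal basis define $Q_{kl}=\sum_{i,j}T_{ijk}T_{ijl}$ and
\begin{gather*}
C=|T|^2,\quad E=\sum\mu_iT_{ijk}^2,\quad \mathcal A=\sum\mu_i^2T_{ijk}^2,\quad \mathcal B=\sum\mu_i\mu_jT_{ijk}^2,\quad G=2C-\mathcal A,\\
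N_l=\sum_{i,j,k}U_{ijkl}^2,\qquad \mathcal P=\sum T_{ijk}T_{abk}U_{ijab},\qquad L(\cdot)=\sum_a\mu_a(\cdot)_{;aa}.
\end{gather*}
Differentiating $\tr\phi$ and $|\phi|^2$ gives
\begin{equation}\label{traces}
\sum_iT_{iik}=\sum_i\mu_iT_{iik}=0,\qquad\sum_iU_{iikl}=0,\qquad\sum_i\mu_iU_{iikl}=-Q_{kl}.
\end{equation}
By \eqref{ricci}, a component of $U$ depends only on the multiset of its indices, except that
\begin{equation}\label{skew}
U_{iijj}-U_{jjii}=(\mu_i-\mu_j)K_{ij}.
\end{equation}
Summing \eqref{skew} over $j$ gives $\Delta\phi=-\kappa\phi+3H(\phi^2-2\,\mathrm{Id})$, and hence Simons' identity
\begin{equation}\label{simons}
C=-\sum_{i<j}(\mu_i-\mu_j)^2K_{ij}=6\kappa-18HF .
\end{equation}
Summing with the weights $\mu_j$ gives
\begin{equation}\label{Lphi}
L\phi=-Q+6\phi^2-6F\phi+(C/3-12)\,\mathrm{Id}.
\end{equation}
A trace-free $3\times3$ matrix $Z$ satisfies $\tr Z^4=\frac12(\tr Z^2)^2$ and $\tr Z^5=\frac56\tr Z^2\tr Z^3$. Take $Z=\phi+s\nabla_k\phi$, compare the coefficients of $s^2$, and sum over $k$. With \eqref{CH} this yields
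\begin{equation}\label{contr}
\mathcal B=2G-C,\qquad\sum\mu_i^3T_{ijk}^2=3E+2FC,\qquad\sum\mu_i^2\mu_jT_{ijk}^2=-FC .
\end{equation}
We also have
\begin{gather}
\tr(\phi^2\Delta\phi)=18H-6\kappa F,\qquad\tr(\phi^2L\phi)=36(1-F^2)+G,\label{tr2}\\
F_{kl}=\tfrac12\sum_i\mu_i^2U_{iikl}+\sum_{i,j}\mu_iT_{ijk}T_{ijl},\label{hess}
\end{gather}
and therefore
\begin{equation}\label{DF}
\Delta F=9H-3\kappa F+E,\qquad LF=18(1-F^2)-C+\tfrac52G .
\end{equation}

Suppose now that $|F|<1$. For cyclic $(i,j,k)$ put $\nu_k=\mu_i-\mu_j$, and let $\Pi=\nu_1\nu_2\nu_3$. Then
\begin{equation}\label{nu}
\begin{gathered}
\sum_l\mu_l^2\nu_l=-\Pi,\quad \Pi^2=108(1-F^2),\quad\nu_k^2=12-3\mu_k^2,\quad\nu_i\nu_j=3-3\mu_k^2,\\
\nu_j-\nu_i=3\mu_k,\quad \mu_k/\nu_k=-6(\mu_k+F)/\Pi,\quad\Pi\nu_k=18(2-\mu_k^2+F\mu_k).
\end{gathered}
\end{equation}
By \eqref{traces} there are numbers $u_k$ with $T_{llk}=\nu_lu_k$ for all $l$. Writing $t=T_{123}$, we obtain
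\begin{equation}\label{uform}
\begin{gathered}
F_k=-\tfrac12\Pi u_k,\qquad C=6t^2+6\sum(5+\mu_k^2)u_k^2,\\
E=12\sum(\mu_k-2F)u_k^2,\qquad G=12\sum(2-F\mu_k)u_k^2 .
\end{gathered}
\end{equation}

\subsection{Two Bochner-type identities}
The following identities hold at every point. Their minimal versions in $S^4$ appear in \cite{QT}.
\begin{align}
|U|^2+9H\Delta F&=3\kappa C-15G-15HE,\label{B1}\\
\sum_l\mu_lN_l+9H\,LF&=3\mathcal P+18FC-(15-\kappa)E-12HG.\label{B2}
\end{align}
To prove them, let the weights $\varepsilon_a$ be either all $1$ or all $\mu_a$. By \eqref{ricci},
\begin{multline*}
h_{ij;kaa}-h_{ij;aak}=\sum_b\bigl[(\nabla_aR_{kaib})h_{bj}+(\nabla_aR_{kajb})h_{ib}\\
+2R_{kaib}T_{bja}+2R_{kajb}T_{iba}+R_{kaab}T_{ijb}\bigr].
\end{multline*}
By \eqref{traces}, $\sum_a\varepsilon_a\nabla_aR_{kaib}=(\varepsilon_i\lambda_i-\varepsilon_b\lambda_b)T_{ikb}$. Multiplying the commutator by $\varepsilon_aT_{ijk}$ and summing therefore gives
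\[
\Gamma_\varepsilon=\sum_{i,j,k}T_{ijk}^2\Bigl[-(\mu_i-\mu_j)(\varepsilon_i\lambda_i-\varepsilon_j\lambda_j)+4\varepsilon_iK_{ij}+\sum_{a\ne i}\varepsilon_aK_{ai}\Bigr].
\]
Using \eqref{contr} we find
\[
\Gamma_1=-2\kappa C+9HE+15G,\qquad\Gamma_\mu=(3-\kappa)E-12FC+12HG.
\]
Differentiating the formulas for $\Delta\phi$ and $L\phi$ gives
\[
\sum T_{ijk}h_{ij;aak}=-\kappa C+6HE,\qquad\sum\mu_aT_{ijk}h_{ij;aak}=-3\mathcal P+12E-6FC .
\]
Now expand $\frac12\Delta C$ and $\frac12LC$. By \eqref{simons} they equal $-9H\Delta F$ and $-9H\,LF$, and \eqref{B1}, \eqref{B2} follow.

\subsection{Three crucial lemmas}
The first lemma describes a minimum of $F$ at which the principal curvatures are distinct.

\begin{lemma}\label{lem:min}
Suppose $F$ has a local minimum at $p$ and $|F(p)|<1$. Then $F(p)\le H$. If $F(p)=H$, then $\kappa=3$. If $F(p)<H\le0$, then $\kappa<3$ and $H>-\frac{11}{16}$.
\end{lemma}

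\begin{proof}
At $p$ we have $u=0$, so $E=G=0$, $C=6t^2$ and $Q_{kl}=2t^2\delta_{kl}$. Put $\rho=1-F^2>0$. By \eqref{simons} and \eqref{DF},
\begin{equation}\label{crit}
\Delta F=9H\rho-\tfrac12CF,\qquad LF=18\rho-C .
\end{equation}
If $C=0$, then \eqref{B1} reads $|U|^2+81H^2\rho=0$. Then $U=0$ and $\nabla^2F=0$, which contradicts $LF=18\rho$. Hence $C>0$.

Put $z_k=2F_{kk}/C\ge0$, $z_0=\sum z_k$, $z_\mu=\sum\mu_kz_k$ and $\Lambda=1+z_\mu/2$. Equations \eqref{crit} and \eqref{simons} become
\begin{equation}\label{Lam}
C\Lambda=18\rho,\qquad H\Lambda=F+z_0,\qquad\kappa\Lambda=3(1+Fz_0).
\end{equation}
Thus $\Lambda>0$ and $(H-F)\Lambda=\sum(1-F\mu_k/2)z_k$. Since $|F\mu_k|<2$, we get $F\le H$, with equality only if $z=0$. In that case $\kappa=3$.

Next we determine $U$. Since $\nabla C=0$ and $t\ne0$, we have $U_{123k}=0$. By \eqref{traces} it follows that $U_{llij}=0$ whenever $i\ne j$. For cyclic $(i,j,k)$, equations \eqref{traces} and \eqref{hess} give
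\[
U_{kkkk}=\nu_kq_k,\quad U_{iikk}=\nu_iq_k-\frac{2t^2}{\nu_k},\quad U_{jjkk}=\nu_jq_k+\frac{2t^2}{\nu_k},\quad\text{where } q_k=-\frac{Cz_k}{\Pi}.
\]
Here $N_k=U_{kkkk}^2+3U_{iikk}^2+3U_{jjkk}^2$ and $\mathcal P=-2t^2\sum\nu_kq_k$. By \eqref{nu},
\begin{align*}
36\rho N_k/C^2&=2(5+\mu_k^2)z_k^2+12(\mu_k+F)z_k+2(1-\mu_k^2)^2,\\
36\rho\mathcal P/C^2&=2\sum(2-\mu_k^2+F\mu_k)z_k .
\end{align*}
Note that $\sum(1-\mu_k^2)^2=9$ and $\sum\mu_k(1-\mu_k^2)^2=18F$. Multiplying \eqref{B1} and \eqref{B2} by $36\rho/C^2=2\Lambda/C$ and using \eqref{Lam}, we obtain
\begin{align}
2\sum(5+\mu_k^2)z_k^2+9z_0^2+12z_\mu+3Fz_0&=0,\label{O}\\
2\sum\mu_k(5+\mu_k^2)z_k^2+9z_0z_\mu+\sum(18\mu_k^2-3F\mu_k-12)z_k&=0.\label{W}
\end{align}

Assume $F<H\le0$. Then $0<z_0\le-F$ by \eqref{Lam}. Since $\mu_k^2<4$, equation \eqref{O} gives
\[
12(z_\mu-2Fz_0)=-27Fz_0-9z_0^2-2\sum(5+\mu_k^2)z_k^2>(27-9-18)z_0^2=0 .
\]
Hence $(3-\kappa)\Lambda=\frac32(z_\mu-2Fz_0)>0$, that is, $\kappa<3$.

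Finally, subtract $\mu_3$ times \eqref{O} from \eqref{W}. The quadratic terms are then nonnegative, so
\[
\sum\ell(\mu_k)z_k\le0,\qquad\text{where }\ell(\mu)=18\mu^2-3F\mu-12-\mu_3(12\mu+3F).
\]
By \eqref{CH}, $\ell(\mu_3)=3(4-\mu_3^2)(\mu_3^2-1)>0$. Suppose $F\le-\frac{11}{16}$. Then \eqref{CH} gives $\mu_2\ge\frac12$, $\mu_3<-\frac{19}{10}$ and $-F\le\frac32\mu_2$. Therefore
\[
\ell(\mu_1)>\ell(\mu_2)\ge\tfrac92+1-12+\tfrac{19}{10}\cdot\tfrac{15}4>0 .
\]
This forces $z=0$, a contradiction. So $H>F>-\frac{11}{16}$.
\end{proof}

The second lemma gives the opposite bound for $\kappa$ on the level set $\{F=H\}$.

\begin{lemma}\label{lem:level}
If $-\frac{11}{16}\le H\le0$ and $F(p)=H$ at some point $p$, then $\kappa\ge3$.
\end{lemma}

\begin{proof}
We work at $p$. By \eqref{traces} we can write $U_{llkk}=\nu_ly_k-\mu_lQ_{kk}/6$, so that $\sum_l\mu_l^2U_{llkk}=-\Pi y_k-FQ_{kk}$. Sum over $k$ with the weights $1$ and $\mu_k$. By \eqref{uform}, $G+FE=24(1-F^2)|u|^2$, so \eqref{simons} and \eqref{tr2} give
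\[
-\Pi\sum y_k=18H(1-F^2),\qquad-\Pi\sum\mu_ky_k=(1-F^2)(36+24|u|^2).
\]
Summing over the cyclic triples $(i,j,k)$ and using \eqref{nu}, we get
\[
\sum\frac{U_{jjkk}-U_{iikk}}{\nu_k}=\frac C6-\frac{18}\Pi\sum(\mu_k+F)y_k=\kappa+6+4|u|^2 .
\]
Now $|U|^2\ge\frac32\sum(U_{jjkk}-U_{iikk})^2$ and $\sum\nu_k^{-2}=81/\Pi^2$. The Cauchy--Schwarz inequality yields
\[
|U|^2\ge2(1-H^2)(\kappa+6+4|u|^2)^2 .
\]
On the other hand, for $F=H$ the identity \eqref{B1} reads
\[
|U|^2=18\kappa^2-27H^2(\kappa+3)-\sum(360+108H\mu_k-576H^2)u_k^2 .
\]
Comparing the two, we obtain
\[
(8+H^2)(2\kappa+3)(\kappa-3)\ge\sum\bigl[360+108H\mu_k-576H^2+16(1-H^2)(\kappa+6)\bigr]u_k^2 .
\]
Here $\kappa\ge0$ by \eqref{simons}, and $\mu_k\le\sqrt3<\frac74$ because $F\le0$. So each bracket is at least $456-189|H|-672H^2$, which is positive for $|H|\le\frac{11}{16}$. Hence $\kappa\ge3$.
\end{proof}

The third lemma concerns the points where $F=-1$, that is, $(\mu_1,\mu_2,\mu_3)=(1,1,-2)$. Define the constant
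\[
m=H+\kappa/3 .
\]
At such a point $K_{13}=-m$, $C=18m$ and $\nabla F=0$. By \eqref{traces}, after a rotation of $e_1,e_2$,
\begin{gather*}
T_{111}=-T_{122}=\beta_1,\quad T_{112}=-T_{222}=\beta_2,\quad T_{113}=-T_{223}=\gamma\ge0,\\
T_{123}=T_{33k}=0 .
\end{gather*}
Put $a=\gamma^2$ and $b=\beta_1^2+\beta_2^2$, so that $3a+2b=9m$. By \eqref{traces} and \eqref{skew} there are real numbers $\xi,\eta,\zeta_1,\zeta_2$ such that
\begin{equation}\label{Ucomp}
\begin{gathered}
U_{1111}=U_{2222}=\xi-\tfrac{a+b}2,\quad U_{1122}=U_{2211}=-\xi-\tfrac{a+b}6,\quad U_{1112}=-U_{1222}=\eta,\\
U_{1113}=\zeta_1-\tfrac{\gamma\beta_1}2,\qquad U_{1223}=-\zeta_1-\tfrac{\gamma\beta_1}6,\\
U_{1123}=\zeta_2-\tfrac{\gamma\beta_2}6,\qquad U_{2223}=-\zeta_2-\tfrac{\gamma\beta_2}2,\\
U_{3311}=U_{3322}=\tfrac{2(a+b)}3,\quad U_{1133}=U_{2233}=-\tfrac a3,\quad U_{3312}=0,\\
U_{3331}=\tfrac{2\gamma\beta_1}3,\quad U_{3332}=\tfrac{2\gamma\beta_2}3,\quad U_{3333}=\tfrac{2a}3 .
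\end{gathered}
\end{equation}
Near the point, $\mu_3$ is simple and has a smooth unit eigenvector $e_3$. Let $\sigma$ be the trace-free part of $\phi|_{e_3^\perp}$. It is a section of a rank two bundle, and its zero set is $\{F=-1\}$. Its differential at a zero is
\[
v\longmapsto(\beta_1v_1+\beta_2v_2+\gamma v_3,\ \beta_2v_1-\beta_1v_2),
\]
which is onto exactly when $b>0$.

\begin{lemma}\label{lem:mult}
Suppose $H\le0$, $m>0$ and $F(p)=-1$. Then
\begin{equation}\label{line}
35m+102H+156=0,
\end{equation}
and at $p$ we have $a=\xi=\eta=0$, $b=\frac92m$ and $\zeta\perp\beta$. The length $|\zeta|$ is positive and depends only on $m$ and $H$. Near $p$ the set $\{F=-1\}$ is a geodesic tangent to $e_3$. In a parallel frame along it, $\beta'=\zeta$.
\end{lemma}

\begin{proof}
At a point with $F=-1$ we have $E=G=4b$. By \eqref{DF}, $\Delta F=3a+6b$ and $LF=6b-6a$. Also $\sum\mu_lN_l=|U|^2-3N_3$, and \eqref{Ucomp} gives
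\begin{gather*}
|U|^2=8\xi^2+8\eta^2+16|\zeta|^2+\tfrac19(40a^2+88ab+30b^2),\\
N_3=4|\zeta|^2+\tfrac{10}9a^2+\tfrac53ab,\qquad\mathcal P=4a\xi+\tfrac23a^2-2ab-\tfrac43b^2 .
\end{gather*}
Since $\kappa=3(m-H)$, identity \eqref{B1} becomes $|U|^2=\frac12C^2-60b-H(81a+150b)$. Inserting this in \eqref{B2}, we arrive at
\begin{align}
16|\zeta|^2+8\xi^2+8\eta^2&=\tfrac19(122a^2+128ab+42b^2)-60b-H(81a+150b),\label{I}\\
4|\zeta|^2+4a\xi&=\tfrac19(38a^2+63ab+28b^2)+36a+24b-H(45a+12b).\label{II}
\end{align}
With $s=4\xi-a$, the three equations $\nabla C=0$ are
\begin{equation}\label{III}
6\gamma\zeta_1=-\beta_1s-4\beta_2\eta,\qquad6\gamma\zeta_2=\beta_2s-4\beta_1\eta,\qquad\beta_1\zeta_1+\beta_2\zeta_2=0 .
\end{equation}

If $b>0$, then $\{F=-1\}$ is locally a curve with tangent $v=e_3-\frac\gamma b(\beta_1e_1+\beta_2e_2)$. Let a prime denote differentiation along $v$. Differentiating $\phi e_3=-2e_3$ gives
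\[
e_3'=n_1e_1+n_2e_2,\qquad(n_1,n_2)=\frac a{3b}(\beta_1,-\beta_2).
\]
Transport $e_1,e_2$ along the curve by $e_i'=-n_ie_3$. At the initial point,
\[
T_{111}'=U_{111v}-3n_1\gamma,\quad T_{112}'=U_{112v}-n_2\gamma,\quad T_{123}'=U_{123v}+n_1\beta_2-n_2\beta_1 .
\]
By \eqref{Ucomp} and \eqref{III} this means
\begin{equation}\label{ode0}
\begin{gathered}
T_{111}'=-\frac{3a\gamma}{4b}\beta_1+\frac{3a+2b}{2b}\zeta_1,\qquad T_{112}'=\frac{3a\gamma}{4b}\beta_2+\frac{3a+2b}{2b}\zeta_2,\\
T_{123}'=\frac\gamma b(\beta_2\zeta_1-\beta_1\zeta_2)+\frac ab\beta_1\beta_2 .
\end{gathered}
\end{equation}

\emph{Step 1: there is no point with $a>0$ and $b>0$.} Suppose there is, and work on a short arc of the curve through it. The angle
\[
\chi=2\arg(T_{111}+iT_{112})-3\arg(T_{113}+iT_{123})
\]
does not change when $e_1,e_2$ are rotated, and it equals $2\arg(\beta_1+i\beta_2)$ in the normal form. By \eqref{III} there is a function $w$ with
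\[
s=w\sin\chi,\qquad4\eta=-w\cos\chi,\qquad\zeta=\frac w{6\gamma}(-\beta_2,\beta_1).
\]
Let a dot denote differentiation along $b\gamma v$. Then \eqref{ode0} gives
\begin{equation}\label{ode}
\dot a=-\tfrac23\dot b=a^2b\cos\chi,\qquad\dot\chi=\tfrac32a(a-b)\sin\chi+\tfrac16(3a+5b)w .
\end{equation}
Equation \eqref{II} and the difference of \eqref{I} and \eqref{II} become
\begin{align}
\frac{b}{9a}w^2+as=R&:=\tfrac{29}9a^2+7ab+\tfrac{28}9b^2+36a+24b-H(45a+12b),\label{R}\\
\frac{3m}{2a}w^2=P&:=\tfrac{59}6a^2+\tfrac{65}9ab+\tfrac{14}9b^2-36a-84b-H(36a+138b).\label{P}
\end{align}
Since $H\le0$, we have $R>0$. Hence $w\ne0$ and $P>0$ on the arc.

If $\cos\chi\equiv0$ on the arc, then $w^2=s^2$ and $\dot\chi=0$. So $s=9a(b-a)/(3a+5b)$, which lies between $-3a$ and $\frac95a$. The left side of \eqref{R} is then at most $ab+\frac95a^2<R$, which is impossible.

Thus $\cos\chi\ne0$ on a subarc, where $b$ is a coordinate. Substitute $a=3m-\frac23b$ and regard $P$ and $R$ as quadratic polynomials in $b$. Their leading coefficients are $\frac{10}9$ and $-\frac{10}{81}$. Put
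\[
Y=aw\sin\chi=R-\frac{2b}{27m}P .
\]
By \eqref{P}, $\dot w/w=\frac12(\dot a/a+\dot P/P)$. Differentiating $aw\sin\chi$ by \eqref{ode} and dividing by $a^2\cos\chi$, we get
\[
\frac34bY\frac{P_b}P-\frac32(bY)_b=\Bigl(1+\frac b{3m}\Bigr)P,
\]
where the subscript means $d/db$. In terms of $R$ this is
\begin{equation}\label{rat}
\frac34bR\frac{P_b}P-\frac32(bR)_b=P+\frac{bP}{9m}-\frac{b^2P_b}{18m}.
\end{equation}
This holds on an interval, so it is an identity of rational functions of $b$. Let $j\in\{0,1,2\}$ be the order of vanishing of $P$ at $b=0$. Letting $b\to0$ in \eqref{rat} gives $(\frac34j-\frac32)R(0)=P(0)$, where
\[
R(0)=29m^2+108m-135Hm>0,\qquad P(0)=\tfrac{177}2m^2-108m-108Hm .
\]
The case $j=0$ is impossible, because $2P(0)+3R(0)=264m^2+108m-621Hm>0$. The case $j=1$ is impossible, because $R(0)\ne0$. If $j=2$, then $P=\frac{10}9b^2$ and \eqref{rat} reduces to $-\frac32bR_b=\frac{10}9b^2$. But the coefficient of $b^2$ on the left is $\frac{10}{27}$. This completes Step 1.

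\emph{Step 2: there is no point with $b=0$.} At such a point $a=3m>0$. Then $\zeta=0$ by \eqref{III}, and $\xi>0$ by \eqref{II}. Take normal coordinates $x$ and the radially parallel frame, and rotate this frame by the smallest rotation taking its third vector to the eigenvector $e_3$. In terms of the components in the parallel frame, $\phi|_{e_3^\perp}$ has the matrix
\[
\phi_{ij}+\tfrac13\phi_{i3}\phi_{j3}+O(|x|^3),\qquad i,j\le2 .
\]
Here $\phi_{13}=\gamma x_1+O(|x|^2)$ and $\phi_{23}=-\gamma x_2+O(|x|^2)$. The diagonal component of $\sigma$ is $\gamma x_3+O(|x|^2)$, so it vanishes on a surface tangent to $\{x_3=0\}$. On that surface the off-diagonal component is
\[
\tfrac12\eta(x_1^2-x_2^2)-(\xi+\tfrac a2)x_1x_2+O(|x|^3).
\]
This is a nondegenerate saddle. By the Morse lemma $\sigma$ has zeros arbitrarily near the origin at which its differential is onto. At those points $b>0$, and $a>0$ by continuity, contrary to Step 1.

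\emph{Step 3.} We now know that $a=0$ and $b=\frac92m$ wherever $F=-1$. Then \eqref{III} gives $\xi=\eta=0$ and $\zeta\perp\beta$, and \eqref{II} determines $|\zeta|>0$. Eliminating $|\zeta|$ from \eqref{I} and \eqref{II} gives $\frac{70}9b+156+102H=0$, which is \eqref{line}. Finally $v=e_3$ and $e_3'=0$, and \eqref{ode0} reads $\beta'=\zeta$.
\end{proof}

\section{Extension of local hypersurfaces}\label{sec3}

In this section $M^n\subset\M^{n+1}(c)$ is a solution of any dimension. We show that its covariant derivatives satisfy analytic estimates with constants independent of the point.

\subsection{The algebra of covariant derivatives}
Let $\mathcal F$ be a connected component of the orthonormal frame bundle of $M$, and let $D_1,\dots,D_n$ be its standard horizontal vector fields. The components $h_{ij;i_1\dots i_k}$ are analytic functions on $\mathcal F$, and $D_l$ appends the index $l$. Let $\cR$ be the unital $\R$-algebra they generate. It is an integral domain, and each $D_l$ is a derivation of it.

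The next lemma is the bound of \cite[\S3.2]{QT}. What matters for us is that its proof is purely algebraic.

\begin{lemma}\label{lem:bound}
There are constants $C_k$, depending only on $k,n,c,H,|\phi|^2$, such that every $\R$-algebra homomorphism $\chi:\cR\to\R$ satisfies $|\chi(h_{ij;i_1\dots i_k})|\le C_k$.
\end{lemma}

\begin{proof}
Write $J_k=\nabla^kh$. Since $H$ is constant, $\Delta J_0$ is a polynomial in $J_0$. The commutator $[\Delta,\nabla]J_k$ has the form $R*J_{k+1}+\nabla R*J_k$. By \eqref{ricci} and induction, $\Delta J_k$ is a universal contraction polynomial in $J_0,\dots,J_k$.

We claim that $|J_k|^2=P_k(J_0,\dots,J_{k-1})$ for a contraction polynomial $P_k$. For $k=0$, $P_0$ is the constant $|A|^2$. The inductive step is
\[
|J_{k+1}|^2=\tfrac12\Delta P_k-\langle J_k,\Delta J_k\rangle,
\]
whose right side involves only $J_0,\dots,J_k$. These are identities in $\cR$. Applying $\chi$ to them proves the lemma by induction on $k$.
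\end{proof}

For $\alpha\in\mathbb N^n$ with $|\alpha|\ge2$, let $h_\alpha$ be the component with $\alpha_i$ indices equal to $i$, written in nondecreasing order. Let $\epsilon_l$ be the $l$th unit multi-index. By the Codazzi equation and \eqref{ricci}, the $h_\alpha$ generate $\cR$, and
\begin{equation}\label{Dh}
D_lh_\alpha=h_{\alpha+\epsilon_l}+\text{a polynomial in the }h_\beta\text{ with }|\beta|\le|\alpha|.
\end{equation}

\begin{lemma}\label{lem:fg}
There is an integer $k_0\ge2$ with the following property. The subalgebra $\cR_0$ generated by the $h_\alpha$ with $|\alpha|\le k_0$ contains an element $\delta\ne0$ such that $\cR\subset\cR_0[1/\delta]$.
\end{lemma}

\begin{proof}
Order the multi-indices by degree and then lexicographically. Let $\cR_{<\alpha}$ be the subalgebra generated by the $h_\beta$ with $\beta<\alpha$. By \eqref{Dh}, $D_l\cR_{<\alpha}\subset\cR_{<\alpha+\epsilon_l}$.

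Call $\alpha$ \emph{dependent} if $h_\alpha$ is algebraic over the fraction field of $\cR_{<\alpha}$. In that case choose a nonzero polynomial $f$ of least degree with coefficients in $\cR_{<\alpha}$ and $f(h_\alpha)=0$. Its separant $s_\alpha=f'(h_\alpha)$ is nonzero. Applying the $D_l$ repeatedly to $f(h_\alpha)=0$ gives
\begin{equation}\label{sep}
s_\alpha h_{\alpha+\beta}\in\cR_{<\alpha+\beta}\qquad\text{for all }\beta\in\mathbb N^n\setminus\{0\}.
\end{equation}
By Dickson's lemma, only finitely many dependent multi-indices are minimal for the componentwise partial order. Let $\delta$ be the product of their separants, and let $k_0\ge2$ bound their degrees.

If $|\beta|>k_0$, then by \eqref{sep} the element $h_\beta$ either lies in $\cR_{<\beta}[1/\delta]$ or is transcendental over it. Hence $\cR[1/\delta]$ is a polynomial ring over $\cR_0[1/\delta]$ in those $h_\beta$ for which the second alternative holds. Evaluation at a frame where $\delta\ne0$ is a homomorphism $\cR_0[1/\delta]\to\R$. It extends to $\cR[1/\delta]$ with arbitrary values of these $h_\beta$. By Lemma~\ref{lem:bound} there can be no such $h_\beta$.
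\end{proof}

\subsection{Uniform analytic estimates}
We use two forms of Hironaka's desingularization \cite[Theorem~0.1 and Corollary~4.9]{BM}.
\begin{itemize}
\item A closed subanalytic subset of $\R^N$ is the image of a real analytic manifold under a proper real analytic map.
\item Let $f$ be real analytic on a manifold $W$ and not identically zero on any component. Then there is a proper surjective real analytic map from a manifold to $W$ such that the pullback of $f$ is locally a monomial in the coordinates times a unit.
\end{itemize}
For a polynomial $f$, let $\|f\|$ be the sum of the absolute values of its coefficients.

\begin{lemma}\label{lem:div}
Let $Z\subset\R^N$ be a bounded semialgebraic set, and let $d$ be a polynomial without zeros on $Z$. There is $B\ge1$ such that, for every integer $k\ge0$ and every polynomial $f$ with $f/d^k$ bounded on $Z$,
\[
\sup_Z|f/d^k|\le B^{k+\deg f}\|f\| .
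\]
\end{lemma}

\begin{proof}
Apply the first result to $\overline Z$, discard the components on which the pullback of $d$ vanishes identically, and apply the second result. We get a compact analytic manifold $W$ and an analytic map $\pi$ with $Z\subset\pi(W)\subset\overline Z$, such that $d\circ\pi$ is locally a monomial times a unit.

Cover $W$ by finitely many coordinate cubes $\{|z_j|<r\}$ that are small in the following sense. The map $\pi$ extends holomorphically to a neighborhood of the closed polydisc $\{|z_j|\le r\}$, and there $d\circ\pi$ is a monomial $z^\alpha$ times a nowhere vanishing function. Choose $B\ge1$ so that, on each torus $\{|z_j|=r\text{ for all }j\}$, both $|d\circ\pi|^{-1}$ and the moduli of the components of $\pi$ are at most $B$.

If $f/d^k$ is bounded on $Z$, then $|f|\le\mathrm{const}\,|d|^k$ on $\overline Z$. So $|f\circ\pi|\le\mathrm{const}\,|z^{k\alpha}|$ at the real points of each polydisc. Hence $z^{k\alpha}$ divides the Taylor series of $f\circ\pi$, and $(f/d^k)\circ\pi$ is holomorphic near the closed polydisc. Its modulus attains its maximum on the torus, where it is at most $B^{k+\deg f}\|f\|$.
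\end{proof}

\begin{proposition}\label{prop:an}
There is a constant $K$, depending on $M$, such that $|h_{ij;i_1\dots i_k}|\le K^{k+1}k!$ on $\mathcal F$ for all $k$.
\end{proposition}

\begin{proof}
Let $y=(y_1,\dots,y_N)$ list the generators of $\cR_0$, and write $\delta=d(y)$ with a polynomial $d$. Let $Z\subset\R^N$ be the set of real zeros of the ideal of relations among the $y_j$ at which $d\ne0$. It is semialgebraic, and its points are the homomorphisms $\cR_0[1/\delta]\to\R$. By Lemmas~\ref{lem:bound} and \ref{lem:fg}, every element of $\cR$ defines a bounded function on $Z$. In particular $Z$ is bounded.

After replacing $\delta$ by a power, we have $D_ly_j=f_{lj}(y)/\delta$ with polynomials $f_{lj}$. Put $\partial^{(l)}=\sum_jf_{lj}\,\partial/\partial y_j$. For every polynomial $f$,
\[
D_l\Bigl(\frac{f(y)}{\delta^{2k}}\Bigr)=\frac{(d\,\partial^{(l)}f-2kf\,\partial^{(l)}d)(y)}{\delta^{2k+2}} .
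\]
By induction $h_{ij;i_1\dots i_k}=f_k(y)/\delta^{2k}$, where $\deg f_k\le K_1(k+1)$ and $\|f_k\|\le K_1^kk!$ for some $K_1$ independent of $k$ and of the indices. This element lies in $\cR$, so $f_k/d^{2k}$ is bounded on $Z$. Lemma~\ref{lem:div} then bounds it by $K^{k+1}k!$. Every frame with $\delta\ne0$ gives a point of $Z$, and these frames are dense in $\mathcal F$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ext}}
\begin{proof}
Consider the space of germs of cooriented analytic hypersurfaces of $\M^{n+1}(c)$, with the sheaf topology. It is Hausdorff by the identity theorem. Let $\iota$ send a point of $M$ to its germ, and let $\hat M$ be the connected component containing $\iota(M)$. This is an analytic manifold immersed in $\M^{n+1}(c)$, and $\iota$ is a local isometry. By analytic continuation $\hat M$ is a solution with the same constants, so Proposition~\ref{prop:an} applies to it.

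Fix $p\in\hat M$ and a frame at $p$. The series
\[
\hat h_{ij}(x)=\sum_k\frac1{k!}\sum_{i_1,\dots,i_k}h_{ij;i_1\dots i_k}(p)\,x_{i_1}\cdots x_{i_k}
\]
converges and is bounded on a ball $|x|<r$ in $\mathbb C^n$, with radius and bound independent of $p$. Realize $\M^{n+1}(c)$ in its standard linear model, and move $p$ and its frame to a fixed position by an isometry. Solve the linear system
\[
X'=\sum_ix_ie_i,\qquad e_i'=-cx_iX+\sum_j\hat h_{ij}(tx)x_j\,\nu,\qquad\nu'=-\sum_{i,j}\hat h_{ij}(tx)x_je_i
\]
for $0\le t\le1$, starting from $p$, its frame and its normal. The map $x\mapsto X|_{t=1}$ is holomorphic and uniformly bounded on $|x|<r$, and it sends real points into $\M^{n+1}(c)$. For small real $x$ the system consists of the Gauss and Weingarten equations along the geodesic $\exp_p(tx)$. So this map agrees with $\hat x\circ\exp_p$ near $0$.

By the Cauchy estimates, it is an embedding with bi-Lipschitz constant at most $2$ on a real ball whose radius is independent of $p$. The germs of this embedded ball belong to $\hat M$. Hence all closed metric balls of some fixed radius in $\hat M$ are compact, and $\hat M$ is complete.
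\end{proof}

We will also use limits of complete solutions. By the Arzel\`a--Ascoli theorem for immersions \cite{Sm}, a sequence of complete pointed hypersurfaces, with base points in a compact set and uniform bounds on every $|\nabla^kA|$, subconverges smoothly in the pointed sense to a complete hypersurface. Let $M$ be a complete solution and $p_k\in M$. By Lemma~\ref{lem:bound}, after applying ambient isometries if necessary, $(M,p_k)$ subconverges to a complete pointed solution with the same constants. We call it a \emph{limit of $M$}.

\section{Proof of the rigidity theorem}\label{sec4}

\subsection{Multiple principal curvatures}
We return to $n=3$ and $|\phi|^2=6$.

\begin{proposition}\label{prop:pos}
If $H\le0$ and $m>0$, then $F>-1$ on every complete solution.
\end{proposition}

\begin{proof}
Suppose $F(p)=-1$ at a point of a complete solution $M$. By \eqref{line}, $H<-1$. Since $K_{13}=-m$ at $p$,
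\[
c=-m-(H+1)(H-2)<0,\qquad c+(H-2)^2=6-m-3H>0,
\]
where the last inequality uses \eqref{line} again. So the ambient space is hyperbolic.

\emph{Step 1: the germ of $M$ at $p$ is determined by $(A,T,U)$ at $p$.} Write two solutions with these data as graphs over $T_pM$ in ambient normal coordinates. The graph functions have the same $4$-jet. Suppose their Taylor series first differ in degree $d\ge5$, by a homogeneous polynomial $w$. The functions $\tr A$, $|A|^2$ and $C+18HF$ are the same constants on both graphs. Comparing the lowest order terms gives
\[
\sum w_{ii}=0,\qquad\sum\mu_iw_{ii}=0,\qquad\sum T_{ijk}w_{ijk}=0 .
\]
The first two equations give $w=\operatorname{Re}(\alpha_0z^d+\alpha_1x_3z^{d-1})$, where $z=x_1+ix_2$ and $\alpha_0,\alpha_1\in\mathbb C$. Rotate $e_1,e_2$ so that $\beta_2=0$. Since $a=0$, the third equation is $(\partial_1^3-3\partial_1\partial_2^2)w=0$. On holomorphic functions of $z$ this operator is $4\partial_z^3$. As $d\ge5$, we get $\alpha_0=\alpha_1=0$. By analyticity the two germs coincide.

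\emph{Step 2: the set $\{F=-1\}$ is bounded in the ambient space.} By Lemma~\ref{lem:mult}, this set is near $p$ a geodesic of $M$ and a line of curvature. In the ambient space it is therefore a planar curve of constant curvature $|H-2|>\sqrt{-c}$. So it is an arc of a circle. Let $o$ be the center; the radius depends only on $c$ and $H$.

Along the arc, $\beta$ rotates with constant nonzero speed relative to the parallel vectors $e_1,e_2$. Hence there is a one-parameter group $g_\tau$ of ambient isometries that moves $p$ along the arc and carries $(A,T,U)$ at $p$ to $(A,T,U)$ at $g_\tau(p)$. This group fixes $o$ and acts on the tangent space at $o$ by nontrivial rotations of two orthogonal planes. So its generator $V$ has $o$ as its only zero. By Step 1, $g_\tau$ carries the germ of $M$ at $p$ to the germ at $g_\tau(p)$. Thus $V$ is tangent to $M$ near $p$, and hence everywhere by analyticity.

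Let $V_1$ be any ambient Killing field tangent to $M$. It preserves $F$, so it is tangent to the arc. Hence $V_1-\lambda V$ vanishes at $p$ for some $\lambda\in\R$. The flow of $V_1-\lambda V$ fixes $p$, the normal and the pair $(\phi,T)$ at $p$. The stabilizer of this pair in $O(3)$ is finite, so $V_1=\lambda V$. Apply this to the field constructed from any other point with $F=-1$. It follows that all such points lie on one distance sphere about $o$.

\emph{Step 3: $M$ is bounded in the ambient space.} If not, choose $p_k\in M$ with $\operatorname{dist}(o,p_k)\to\infty$, along which $F$ tends to its lower limit as $\operatorname{dist}(o,\cdot)\to\infty$. On the corresponding limit of $M$, the function $F$ attains its minimum at the base point.

This minimum is not in $(-1,1)$, by Lemma~\ref{lem:min} and $H<-1$. It is not $1$ either. Otherwise $F\equiv1$ on the limit, so $e_1$ would be simple and $\phi$ would have constant eigenvalues $(2,-1,-1)$. Then $T_{1jk}=0$ for $j,k\in\{2,3\}$ up to a multiple of $\delta_{jk}$, which vanishes by \eqref{traces}, and all other components of $T$ vanish by symmetry. This contradicts $C=18m-36H>0$.

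So the minimum is $-1$. By Lemma~\ref{lem:mult}, $\sigma$ has a zero with surjective differential at the base point. Such a zero persists under smooth convergence. Hence $M$ has points with $F=-1$ within bounded distance of $p_k$, contrary to Step 2.

\emph{Step 4.} Now choose $p_k$ along which $\operatorname{dist}(o,\cdot)$ tends to its finite supremum. The corresponding limit lies in a closed ball and touches the boundary sphere at its base point. There all principal curvatures have the same sign and modulus greater than $\sqrt{-c}$. So all $K_{ij}$ are positive, and \eqref{simons} gives $C<0$. This contradiction proves the proposition.
\end{proof}

\begin{proposition}\label{prop:zero}
Let $M$ be a complete solution with $H\le0$, $m=0$ and $\inf F=-1$. Then $F\equiv-1$.
\end{proposition}

\begin{proof}
Put $v=1+F\ge0$. Then $C=-18Hv$. If $H=0$, then $T=0$ and $F$ is constant. So assume $H<0$. By \eqref{DF},
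\begin{equation}\label{veq}
\Delta v=9Hv+E,\qquad Lv=18v(2-v)+18Hv+\tfrac52G,
\end{equation}
and $|E|\le2C=36|H|v$. By the Harnack inequality, either $v\equiv0$ or $v>0$ everywhere.

Suppose $v>0$, and choose $p_k$ with $v(p_k)\to0$. By the Harnack inequality again, the corresponding limit of $M$ has $F\equiv-1$ and $T\equiv0$. Its universal cover is therefore $\Sigma\times\R$, where $\R$ is the $e_3$-direction and $\Sigma$ is the simply connected surface of constant curvature $K_{12}=3(1+H)$. By elliptic estimates, $v/v(p_k)$ subconverges in $C^1_{\rm loc}$ and weakly in $W^{2,2}_{\rm loc}$ to a positive function $\psi$. We lift $\psi$ to $\Sigma\times\R$.

Put $\Theta=|\nabla^\Sigma\psi|^2/\psi$. Where $v$ is small, \eqref{uform} gives $u_j^2=F_j^2/(27v(2-v))$. Hence both $E/v(p_k)$ and $G/v(p_k)$ converge locally uniformly to $\frac23\Theta$. In the same way, the formula for $C$ in \eqref{uform} gives $\frac23\Theta\le18|H|\psi$. In the limit \eqref{veq} becomes
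\[
\Delta^\Sigma\psi+\psi_{33}=9H\psi+\tfrac23\Theta,\qquad\Delta^\Sigma\psi-2\psi_{33}=(36+18H)\psi+\tfrac53\Theta .
\]
The first equation shows that $\psi$ is smooth. Combining these relations,
\[
3\psi_{33}=-9(4+H)\psi-\Theta,\qquad\Delta^\Sigma\log\psi=12(1+H),\qquad|\nabla^\Sigma\log\psi|^2\le27|H| .
\]

If $H>-4$, then $\psi$ is positive and strictly concave on a whole line, which is impossible. If $H\le-4$, then $\Sigma$ is a hyperbolic plane. Integrate the second equation over discs of radius tending to infinity. The ratio of length to area tends to $\sqrt{3(|H|-1)}$, so
\[
12(|H|-1)\le\sqrt{27|H|}\,\sqrt{3(|H|-1)} .
\]
This says $|H|\le\frac{16}7$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
By Theorem~\ref{thm:ext} we may assume that $M$ is complete. We may also assume $|\phi|^2=6$ and, after reversing the normal if necessary, $H\le0$. Suppose that $F$ is not constant. Put $F_-=\inf F$ and $F_+=\sup F$. There are limits $M_\pm$ of $M$ on which $F_-\le F\le F_+$ and $F$ takes the value $F_\pm$ at the base point.

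If $F_-=-1$, then $18m=C\ge0$ at the base point of $M_-$. Proposition~\ref{prop:pos}, applied to $M_-$, excludes $m>0$. Proposition~\ref{prop:zero} excludes $m=0$. Hence $-1<F_-<1$, and Lemma~\ref{lem:min} gives $F_-\le H$.

Suppose $F_-=H$. Then $\kappa=3$ by Lemma~\ref{lem:min}. On $M_-$ the function $w=F-H\ge0$ vanishes at the base point and satisfies $\Delta w=-9w+E$. By \eqref{uform}, $|E|\le\mathrm{const}\,|\nabla w|^2$ near that point. The strong maximum principle and analyticity give $w\equiv0$. So $M_-$ is a complete isoparametric hypersurface with three distinct principal curvatures. By Cartan's classification \cite[Chapter~3]{CR}, $c>0$ and $M_-$ covers a tube around the Veronese surface. This tube is $SO(3)/(\mathbb Z_2\times\mathbb Z_2)$, so $M_-$ is compact. Since a pointed limit of $M$ is compact, so is $M$. Then $F$ attains the value $H$ on $M$ itself, and the same maximum principle gives $F\equiv H$. This contradicts our assumption.

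It remains to consider $F_-<H$. By Lemma~\ref{lem:min}, $\kappa<3$ and $H>-\frac{11}{16}$. We claim that $F_+\ge H$. This is clear if $F_+=1$. Otherwise it follows from Lemma~\ref{lem:min}, applied to $M_+$ with the opposite normal. Therefore $F$ takes the value $H$ on $M$ or on $M_+$. Lemma~\ref{lem:level} now gives $\kappa\ge3$, a contradiction.

Hence $F$ is constant and $M$ is isoparametric. The list in the theorem is the classical one \cite[Chapter~3]{CR}.
\end{proof}

\subsection{Proof of Corollaries \ref{cor:hyp} and \ref{cor:gap}}
\begin{proof}[Proof of Corollary \ref{cor:hyp}]
By Theorem~\ref{thm:main} the hypersurface is isoparametric. Since $c\le0$, it has at most two distinct principal curvatures. If it had two, their product would be $-c\ge0$ by Cartan's formula, which contradicts minimality. So it is totally umbilic and minimal, hence totally geodesic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
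Li, Xu, Xu and Zhao \cite[Theorem~1.1]{LXXZ} prove that a complete minimal hypersurface of $S^{n+1}$, $n\ge4$, with constant $|A|^2>n$ satisfies $|A|^2>\frac85n$. Apply this to the extension given by Theorem~\ref{thm:ext}.
\end{proof}

\end{document}
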